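\documentclass[11pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\m}[1]{\mathbf{#1}}
\newcommand{\I}{\mathbf I}
\newcommand{\Sg}{\boldsymbol\Sigma}
\newcommand{\Gm}{\boldsymbol\Gamma}
\newcommand{\Lm}{\boldsymbol\Lambda}
\newcommand{\Dl}{\boldsymbol\Delta}
\newcommand{\Om}{\boldsymbol\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\allowdisplaybreaks

\begin{document}
\title{Exact Conditions for Generally Strong Interference in Vector Gaussian Interference Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
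\maketitle

\begin{abstract}
Shang and Poor gave sufficient conditions for joint decoding of signal and interference to achieve a boundary point of the capacity region of a vector Gaussian interference channel. A weaker sufficient condition is derived here. Under a nondegeneracy assumption it is also necessary, provided that each interfered receiver whose single-user constraint is active has a signal-to-noise ratio of at least $3.92\ldots$ ($5.93$ dB) in the directions of the interference. This threshold is the best possible for the condition. The converse rests on a sharp bound on the capacity of an additive noise channel in terms of the Fisher information of the noise. For Z interference channels in which the direct link of the interfered user has rank one, the bound also determines the part of the capacity region where that user's rate is at least $1.15$ bits. In particular, the scalar Z channel with weak interference is solved when the signal-to-interference-plus-noise ratio exceeds the threshold, and its slope at Costa's corner point is found when the signal-to-noise ratio does.
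\end{abstract}

\section{Introduction}

A two-user multiple-input multiple-output (MIMO) Gaussian interference channel (IC) is given by
\begin{equation}\label{model}
\m y_1=\m H_1\m x_1+\m F_2\m x_2+\m z_1,\qquad
\m y_2=\m H_2\m x_2+\m F_1\m x_1+\m z_2 .
\end{equation}
All quantities are real, $\m z_i\sim\mathcal N(\m 0,\I)$, and user $i$ has an average power constraint $P_i>0$. We assume $\m F_2\neq\m 0$, and call the channel a Z interference channel (ZIC) if $\m F_1=\m 0$. The capacity region is denoted by $\Cc$. Throughout, $\{i,j\}=\{1,2\}$. Put
\begin{gather*}
g_{si}(\m A,\m B)=\tfrac12\log\left|\I+\m H_i\m A\m H_i^T+\m F_j\m B\m F_j^T\right|,\\
g_i(\m A)=g_{si}(\m A,\m 0),\qquad f_j(\m B)=g_{si}(\m 0,\m B).
\end{gather*}
With input covariances $\m S_i\succeq\m 0$, $\tr\m S_i\le P_i$, joint decoding of the signal and the interference achieves the rates \cite[Lemma 3]{SP}
\begin{equation}\label{JD}
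0\le R_i\le g_i(\m S_i),\qquad R_1+R_2\le g_{si}(\m S_i,\m S_j),\qquad i=1,2.
\end{equation}
For a ZIC the constraint $g_{s2}$ is omitted.

Joint decoding achieves all of $\Cc$ under strong interference \cite{HK,Sato,SCKP}. Shang and Poor \cite{SP} observed that it can be optimal without strong interference, and introduced the following notion.

\begin{definition}
The IC has generally strong interference at $(R_1,R_2)$ if this pair is achieved by joint decoding and lies on the boundary of $\Cc$. It has generally strong interference sum-rate capacity if joint decoding achieves the sum-rate capacity.
\end{definition}

Theorems 1 and 2 of \cite{SP} give sufficient conditions for these two properties. In effect, they ask whether a private message of user $i$ would relax the sum-rate constraint at receiver $j$. Such a message also lowers the single-user bound on $R_j$, and the conditions of \cite{SP} do not count this loss. To count it, one needs a converse that says how fast $R_j$ falls when part of the interference cannot be decoded.

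This difficulty is already present in the scalar ZIC with weak interference, at the corner point where the interfered user has its interference-free rate. The location of that point was stated by Costa \cite{Costa85} and proved by Polyanskiy and Wu \cite{PW}. Costa and Nair \cite{CN} computed the slope there of the Han--Kobayashi region with Gaussian inputs and time sharing. Gohari and Nair \cite{GN}, and Gohari, Nair and Ng \cite{GNN}, bounded the slope of $\Cc$, but their bounds do not meet the achievable value. A complete solution was announced in the preprint \cite{claim}; the later paper \cite{Liu} lists both the slope and the region as open. Gaussian optimality cannot be taken for granted. Liu \cite{Liu} disproved an extremal inequality conjectured in \cite{CNNW} that would have implied it, and Wydaeghe \cite{Wyd} recently gave a two-sided channel for which Gaussian Han--Kobayashi coding is strictly suboptimal.

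Our results involve one constant. Let $r_*=0.2031\ldots$ be the root in $(0,1)$ of $\log r=-2(1-r)$, and put
\[
\gamma_*=\frac1{r_*}-1=3.921\ldots,\qquad
R_*=\tfrac12\log(1+\gamma_*)=1-r_*=0.7968\ldots\ \text{nats}.
\]
We prove the following.
\begin{enumerate}
\item Theorem \ref{thm:suff} is a sufficient condition for generally strong interference that contains both theorems of \cite{SP}. Theorem \ref{thm:nec} is a necessary condition. The two coincide above the signal-to-noise ratio $\gamma_*$.
\item Theorem \ref{thm:Z} goes beyond joint decoding. For a ZIC with $\rank\m H_1=1$, it gives the part of $\Cc$ with $R_1\ge R_*$, and all of $\Cc$ when the power of user 1 is large enough.
\item Proposition \ref{prop:slope} gives the exact slope at Costa's corner point when $P_1\ge\gamma_*$. It also shows that the thresholds in the first two results cannot be lowered.
\end{enumerate}
Below the threshold we do not obtain an exact characterization in general.

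Section II treats MIMO ICs. Sections III and IV specialize to single-input multiple-output (SIMO) and multiple-input single-output (MISO) ICs. Section V contains numerical examples and Section VI concludes. The main entropy inequality is proved in the appendices.

We use the following notation.
\begin{itemize}
\item Logarithms are natural, $h(\cdot)$ is differential entropy, and $\m J(\m y)$ is the Fisher information matrix of the density of $\m y$.
\item $|\m A|$ is the determinant, $\|\cdot\|$ is the Euclidean norm, and $\m A\succeq\m B$ means that $\m A-\m B$ is positive semidefinite.
\item $\Dl_i=\m H_i^T\m H_i-\m F_i^T\m F_i$.
\item $\ell(r)=r-1-\log r$ and $\delta(r)=\max\{0,\,1-r-\ell(r)\}$. On $(0,1)$ we have $\delta(r)>0$ exactly when $r>r_*$, and $\ell(r_*)=1-r_*$. Functions of a symmetric matrix act on its eigenvalues.
\end{itemize}

\section{MIMO ICs}

\subsection{Inner bound}

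To test whether joint decoding can be improved, we allow each user a private message. For a ZIC, let $\Hc$ be the union, over $\m S_i\succeq\m0$ with $\tr\m S_i\le P_i$ and over $\m0\preceq\m K\preceq\m S_2$, of the sets of nonnegative pairs with
\begin{equation}\label{HZ}
\begin{aligned}
R_1&\le g_{s1}(\m S_1,\m K)-f_2(\m K),\\
R_2&\le g_2(\m S_2),\\
R_1+R_2&\le g_{s1}(\m S_1,\m S_2)+g_2(\m K)-f_2(\m K).
\end{aligned}
\end{equation}
This is the Han--Kobayashi region with Gaussian inputs and no time sharing.

\begin{lemma}\label{lem:inner}
Let $\m0\preceq\m K_i\preceq\m S_i$, $\tr\m S_i\le P_i$, and $p_i=g_{si}(\m K_i,\m K_j)-f_j(\m K_j)$. A pair with $R_1\ge p_1$ and $R_2\ge p_2$ is achievable if, for $j=1,2$,
\begin{align}
R_j&\le g_{sj}(\m S_j,\m K_i)-f_i(\m K_i),\label{in1}\\
R_1+R_2&\le g_{sj}(\m S_j,\m S_i)-f_i(\m K_i)+p_i,\label{in2}\\
R_i&\le g_{sj}(\m K_j,\m S_i)-f_i(\m K_i)+p_i-p_j.\label{in3}
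\end{align}
For a ZIC, $\Hc\subseteq\Cc$.
\end{lemma}
\begin{IEEEproof}
Let $U_j$ be the common part of $X_j$, and split $R_j=R_{jp}+R_{jc}$ into nonnegative private and common rates. By \cite{CMGE}, these rates are achievable if, for $j=1,2$,
\begin{align*}
R_{jp}&\le I(X_j;Y_j|U_1U_2), & R_{jp}+R_{ic}&\le I(X_jU_i;Y_j|U_j),\\
R_j&\le I(X_j;Y_j|U_i), & R_j+R_{ic}&\le I(X_jU_i;Y_j).
\end{align*}
Take $X_j$ to be the sum of independent Gaussian vectors: $U_j$ with covariance $\m S_j-\m K_j$, and a private part with covariance $\m K_j$. The choice $R_{jp}=p_j$ gives the first claim. For a ZIC take $\m K_1=\m S_1$, $R_{1c}=0$, $\m K_2=\m K$ and $R_{2p}=\min\{R_2,g_2(\m K)\}$.
\end{IEEEproof}

Since $\Cc$ is convex, a pair with positive entries is on its boundary exactly when it maximizes $\mu_1R_1+\mu_2R_2$ over $\Cc$ for some nonnegative $(\mu_1,\mu_2)\ne(0,0)$. The sum-rate capacity corresponds to $\mu_1=\mu_2=1$. We therefore work with weighted sums, and use the Karush--Kuhn--Tucker conditions of \eqref{JD} in the following form.

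\begin{definition}
Let $(R_1,R_2)$ satisfy \eqref{JD} for $(\m S_1,\m S_2)$. Put
\[
\Sg_i=\I+\m H_i\m S_i\m H_i^T,\qquad \Om_i=\Sg_i+\m F_j\m S_j\m F_j^T .
\]
Attach nonnegative numbers $\alpha_i$, $\beta_i$ and $\eta_i$ to the constraints $R_i\le g_i$, $R_1+R_2\le g_{si}$ and $\tr\m S_i\le P_i$. They are \emph{multipliers} for $(\mu_1,\mu_2)$ if each vanishes when its constraint is slack or omitted, if $\mu_i=\alpha_i+\beta_1+\beta_2$, and if
\begin{equation}\label{W}
\m W_i=\eta_i\I-\frac{\alpha_i}2\m H_i^T\Sg_i^{-1}\m H_i-\frac{\beta_i}2\m H_i^T\Om_i^{-1}\m H_i-\frac{\beta_j}2\m F_i^T\Om_j^{-1}\m F_i
\end{equation}
satisfies $\m W_i\succeq\m0$ and $\tr(\m W_i\m S_i)=0$, for $i=1,2$.
\end{definition}

\subsection{Outer bounds}

The following inequality is the main tool. Its proof is in Appendices A and B.

\begin{lemma}\label{lem:key}
Let $\m v,\m x,\m z$ be independent random vectors in $\R^d$ with finite second moments, and let $\m z\sim\mathcal N(\m0,\I)$. Put $\m y=\m x+\m z$, $\m Q=\Cov(\m v)$ and $\m J=\m J(\m y)$. Let $r\in[r_*,1]$ and $\m0\prec\Lm\preceq r\I$, and suppose that $r\le\frac12$ or $\Lm=r\I$. Then
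\begin{equation}\label{key}
2\left[h(\m v+\m y)-h(\m y)\right]\le\tr(\Lm\m Q)+\tr\ell(\Lm)-\tr\left[(\I-\Lm-\delta(r)\I)(\I-\m J)\right].
\end{equation}
If $r=r_*$, then $\m z$ may have any positive definite covariance matrix.
\end{lemma}

To optimize this bound, define
\[
\psi(\lambda)=\begin{cases}\sqrt{r_*(1-r_*)\lambda},&0\le\lambda\le\gamma_*,\\ \frac12\log(1+\lambda),&\lambda\ge\gamma_*,\end{cases}
\qquad
\Psi(\m Q,\m J)=\sum_k\psi(\lambda_k),
\]
where the $\lambda_k$ are the eigenvalues of $\m Q\m J$. The function $\Psi$ is continuous and is nondecreasing in each positive semidefinite argument.

\begin{lemma}\label{lem:psi}
Let $\m v,\m x,\m z$ be independent in $\R^{nd}$ with finite second moments, let $\m z$ be nondegenerate Gaussian, and put $\m y=\m x+\m z$. Let $\m Q$ and $\m J$ be the averages of the $n$ diagonal $d\times d$ blocks of $\Cov(\m v)$ and of $\m J(\m y)$. Then
\[
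I(\m v;\m v+\m y)=h(\m v+\m y)-h(\m y)\le n\Psi(\m Q,\m J).
\]
\end{lemma}
\begin{IEEEproof}
We will use \eqref{key} with $r=r_*$ and the matrix $\I_n\otimes\Lm$, where $\Lm$ is diagonal. The right side then depends only on $\m Q$ and $\m J$, and it increases with $\m Q$. By continuity we may assume $\m Q\succ\m0$.

Multiplying $\m v$ and $\m y$ by $\I_n\otimes\m L$, with $\m L$ invertible, preserves the mutual information. It replaces $\m Q$ by $\m L\m Q\m L^T$ and $\m J$ by $\m L^{-T}\m J\m L^{-1}$. We can thus make both matrices diagonal, with $(Q_{kk},J_{kk})$ any positive pair whose product is $\lambda_k$. Coordinate $k$ contributes
\[
\tfrac12\left[\Lambda_{kk}Q_{kk}+\ell(\Lambda_{kk})-(1-\Lambda_{kk})(1-J_{kk})\right]
\]
per block. If $\lambda_k\ge\gamma_*$, take $J_{kk}=1$ and $\Lambda_{kk}=1/(1+\lambda_k)$. Otherwise take $\Lambda_{kk}=r_*$ and $r_*Q_{kk}=(1-r_*)J_{kk}$. In both cases the contribution is $\psi(\lambda_k)$.
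\end{IEEEproof}

\begin{remark}
The function $\psi$ is the best possible. For $\lambda\ge\gamma_*$ it is attained by Gaussian vectors. For $\lambda<\gamma_*$ it is approached by using the signal-to-noise ratio $\gamma_*$ in a fraction $\sqrt{\lambda/\gamma_*}$ of the coordinates, with no signal and very large noise in the others. For comparison, the HWI inequality \cite{OV} gives $n\sqrt{\tr\m Q\,\tr\m J}$. Related bounds for log-concave inputs are in \cite{ALPC}. Liu \cite{Liu} singled out the maximization of $h(v+y)-h(y)-\frac12J(y)$ under a power constraint on $v$ as a compact form of the ZIC problem.
\end{remark}

Next we attach a matrix $\Gm_j$ to each covariance $\m S_j$. If $\m F_i\neq\m0$, let
\begin{equation}\label{rj}
r_j=\max\left\{\m u^T\Sg_j^{-1}\m u:\ \m u\in\operatorname{range}\m F_i,\ \|\m u\|=1\right\}.
\end{equation}
Thus $1/r_j-1$ is the smallest signal-to-noise ratio of user $j$ in the directions of the interference. Put
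\begin{equation}\label{Gamma}
\Gm_j=\I-\Sg_j^{-1}-\delta(r_j)\I\qquad\text{if } r_j\le\tfrac12\text{ or }\rank\m F_i=1,
\end{equation}
and $\Gm_j=\m0$ in all other cases, including $\m F_i=\m0$. Always $\m F_i^T\Gm_j\m F_i\succeq\m0$, because $1-r-\delta(r)=\min\{1-r,\ell(r)\}\ge0$.

\begin{lemma}\label{lem:outer}
Let $(\bar R_1,\bar R_2)\in\Cc$. There are matrices $\m0\preceq\m K_i\preceq\bar{\m S}_i$ with $\tr\bar{\m S}_i\le P_i$ such that, for $j=1,2$,
\begin{align}
\bar R_j&\le g_j(\bar{\m S}_j),\label{o1}\\
\bar R_j&\le\Psi\left(\m H_j\bar{\m S}_j\m H_j^T,(\I+\m F_i\m K_i\m F_i^T)^{-1}\right),\label{o2}\\
\bar R_1+\bar R_2&\le g_{sj}(\bar{\m S}_j,\bar{\m S}_i)+g_i(\m K_i)-f_i(\m K_i).\label{o3}
\end{align}
Moreover, with $\m M_i=\m K_i(\I+\m F_i^T\m F_i\m K_i)^{-1}$, every $\m S_j\succeq\m0$ satisfies
\begin{equation}\label{o4}
\bar R_j\le g_j(\m S_j)+\tfrac12\tr\left[\m H_j^T\Sg_j^{-1}\m H_j(\bar{\m S}_j-\m S_j)\right]-\tfrac12\tr\left(\m F_i^T\Gm_j\m F_i\m M_i\right).
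\end{equation}
\end{lemma}
\begin{IEEEproof}
Consider a code of length $n$, and let $\bar{\m S}_i$ be the time average of the covariance of $\m x_i$. Fix $j$ and write $\m F=\m F_i$. Matrices act on sequences letter by letter, and we omit the vanishing terms in Fano's inequality.

Let $\m y=\m F\m x_i^n+\m z_j^n$. Let $\m M$ be the average of the diagonal blocks of $E\Cov(\m x_i^n|\m y)$. The score $-\nabla\log p(\m y)$ equals $E[\m z_j^n|\m y]$, so the diagonal blocks of $\m J(\m y)$ have average $\I-\m F\m M\m F^T$. Comparison with a linear estimator gives
\begin{equation}\label{lin}
\m0\preceq\m M\preceq\bar{\m S}_i(\I+\m F^T\m F\bar{\m S}_i)^{-1}.
\end{equation}

\emph{Single-user bounds.} With $\m v=\m H_j\m x_j^n$ we have $n\bar R_j\le h(\m v+\m y)-h(\m y)$. The bound \eqref{o1} is standard, and Lemma \ref{lem:psi} gives
\begin{equation}\label{o2a}
\bar R_j\le\Psi(\m H_j\bar{\m S}_j\m H_j^T,\I-\m F\m M\m F^T).
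\end{equation}

We show that \eqref{o4} holds with $\m M$ in place of $\m M_i$. When \eqref{Gamma} does not apply, this follows from \eqref{o1} and concavity. Otherwise, split the output space orthogonally into the range of $\m F$ and its complement, indexed by $a$ and $b$. Write $\Sg=\Sg_j$, $\m z=\m z_j^n$, $\Lm=(\Sg^{-1})_{aa}$ and $\m B=\Sg_{ab}\Sg_{bb}^{-1}$. Then $|\Sg|=|\Sg_{bb}|/|\Lm|$ and
\begin{equation}\label{schur}
\m w^T\Sg^{-1}\m w=(\m w_a-\m B\m w_b)^T\Lm(\m w_a-\m B\m w_b)+\m w_b^T\Sg_{bb}^{-1}\m w_b .
\end{equation}
The vector $\m v'=\m v_a-\m B(\m v_b+\m z_b)$ is independent of $\m y_a$, and $\m y_b=\m z_b$. By subadditivity of entropy,
\[
h(\m v+\m y)-h(\m y)\le\left[h(\m v'+\m y_a)-h(\m y_a)\right]+\left[h(\m v_b+\m z_b)-h(\m z_b)\right].
\]
Apply Lemma \ref{lem:key} to the first bracket, with $\I_n\otimes\Lm$ and $r=\max\{r_j,r_*\}$. Bound $h(\m v_b+\m z_b)$ by the cross entropy with $\mathcal N(\m0,\I_n\otimes\Sg_{bb})$, after centering. Adding, and using \eqref{schur} with $\m w=\m v+\m z$, gives
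\[
2\bar R_j\le\log|\Sg|+\tr\left[\Sg^{-1}(\I+\m H_j\bar{\m S}_j\m H_j^T)-\I\right]-\tr(\m F^T\Gm_j\m F\m M),
\]
which is the claim.

\emph{Sum-rate bound.} Giving $\m x_j^n$ to receiver $i$ yields
\[
n(\bar R_1+\bar R_2)\le I(\m x_1^n\m x_2^n;\m y_j^n)+I(\m x_i^n;\m H_i\m x_i^n+\m z_i^n)-I(\m x_i^n;\m y).
\]
The first term is at most $ng_{sj}(\bar{\m S}_j,\bar{\m S}_i)$. For the others we enhance the channel, as in \cite{LS}. Suppose $\m G\succeq\m0$ and $\m G\succeq\Dl_i$. Then $\m H_i\m x_i^n+\m z_i^n$ is a degraded version of $(\m y,\m G^{1/2}\m x_i^n+\m z')$, where $\m z'$ is independent standard noise. Hence the last two terms total at most
\[
I(\m x_i^n;\m G^{1/2}\m x_i^n+\m z'\,|\,\m y)\le\tfrac n2\log|\I+\m G\m M|.
\]
Let $\m E=\m M^{1/2}\Dl_i\m M^{1/2}$, and let $\boldsymbol\Pi$ project onto the span of its eigenvectors with positive eigenvalues. Take $\m G=\m M^{-1/2}\m E\boldsymbol\Pi\m M^{-1/2}$. If $\m M$ is singular, make this choice for $\m M+\epsilon\I$ and let $\epsilon\to0$. With $\m M_i=\m M^{1/2}\boldsymbol\Pi\m M^{1/2}$, the resulting bound is
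\[
\tfrac n2\log|\I+\m E\boldsymbol\Pi|=\tfrac n2\log|\I+\Dl_i\m M_i|.
\]

Since $\m0\preceq\m M_i\preceq\m M$, the bounds \eqref{lin}, \eqref{o2a} and \eqref{o4} remain true for $\m M_i$. Put $\m K_i=\m M_i(\I-\m F^T\m F\m M_i)^{-1}$. For invertible $\m M_i$ this reads $\m K_i^{-1}=\m M_i^{-1}-\m F^T\m F$, so \eqref{lin} gives $\m0\preceq\m K_i\preceq\bar{\m S}_i$. The singular case follows by continuity. Finally,
\begin{equation}\label{ids}
\I-\m F\m M_i\m F^T=(\I+\m F\m K_i\m F^T)^{-1},\qquad
\tfrac12\log|\I+\Dl_i\m M_i|=g_i(\m K_i)-f_i(\m K_i).
\end{equation}
Let $n\to\infty$ along a subsequence on which the matrices converge.
\end{IEEEproof}

\subsection{Sum-rate capacity and capacity region}

\begin{theorem}\label{thm:suff}
Let $(R_1,R_2)$ satisfy \eqref{JD} for $(\m S_1,\m S_2)$. Suppose that some multipliers for $(\mu_1,\mu_2)$ satisfy
\begin{equation}\label{suff}
2\m W_i+\alpha_j\m F_i^T\Gm_j\m F_i\succeq\beta_j\left(\m H_i^T\m H_i-\m F_i^T\m F_i\right),\qquad i=1,2.
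\end{equation}
Then $(R_1,R_2)$ maximizes $\mu_1R_1+\mu_2R_2$ over $\Cc$.
\end{theorem}
\begin{IEEEproof}
Take $(\bar R_1,\bar R_2)\in\Cc$ and the matrices of Lemma \ref{lem:outer}. In \eqref{o3}, bound the concave function $g_{sj}$ by its tangent at $(\m S_j,\m S_i)$. By \eqref{ids}, we also have $g_i(\m K_i)-f_i(\m K_i)\le\frac12\tr(\Dl_i\m M_i)$. Now add \eqref{o3} with weights $\beta_j$ and \eqref{o4} with weights $\alpha_j$. A constraint with a positive multiplier is tight at $(R_1,R_2)$, so
\begin{align*}
\sum_i\mu_i(\bar R_i-R_i)
&\le\sum_i\tr\left[(\eta_i\I-\m W_i)(\bar{\m S}_i-\m S_i)\right]
+\frac12\sum_i\tr\left[(\beta_j\Dl_i-\alpha_j\m F_i^T\Gm_j\m F_i)\m M_i\right]\\
&\le\sum_i\tr\left[\m W_i(\m M_i-\bar{\m S}_i)\right]\le0 .
\end{align*}
The second step uses \eqref{suff}, $\eta_i\tr(\bar{\m S}_i-\m S_i)\le0$ and $\tr(\m W_i\m S_i)=0$. The last step uses $\m M_i\preceq\m K_i\preceq\bar{\m S}_i$.
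\end{IEEEproof}

\begin{remark}
Theorems 1 and 2 of \cite{SP} require, when $\beta_j>0$, a contraction $\m A_i$ such that $\m W_i\succeq\beta_j\m O_i$, where
\[
2\m O_i=(\m H_i-\m A_i\m F_i)^T(\I-\m A_i\m A_i^T)^{-1}(\m H_i-\m A_i\m F_i).
\]
The block matrix $[\m A_i,\ (\I-\m A_i\m A_i^T)^{1/2}]$ has orthonormal rows, which gives $\Dl_i\preceq2\m O_i$. Their hypothesis therefore implies $2\m W_i\succeq\beta_j\Dl_i$, which is \eqref{suff} without the term in $\alpha_j$. So Theorem \ref{thm:suff} contains both results.
\end{remark}

\begin{theorem}\label{thm:nec}
Let $R_1,R_2>0$ satisfy \eqref{JD} for $(\m S_1,\m S_2)$. Assume that the channel is a ZIC, or that
\begin{equation}\label{dec}
R_i<f_i(\m S_i),\qquad i=1,2.
\end{equation}
\begin{enumerate}
\item[(a)] If $(R_1,R_2)$ maximizes $\mu_1R_1+\mu_2R_2$ over $\Cc$, then some multipliers for $(\mu_1,\mu_2)$ satisfy
\begin{equation}\label{nec}
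2\m W_i+\alpha_j\m F_i^T(\I-\Sg_j^{-1})\m F_i\succeq\beta_j\left(\m H_i^T\m H_i-\m F_i^T\m F_i\right),\qquad i=1,2.
\end{equation}
\item[(b)] Suppose that $r_j\le r_*$ for every $j$ with $R_j=g_j(\m S_j)$ and $\m F_i\ne\m0$. Then $(R_1,R_2)$ maximizes $\mu_1R_1+\mu_2R_2$ over $\Cc$ if and only if some multipliers satisfy \eqref{nec}.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
Consider real variables $e_1,e_2$ and matrices $\m K_i,\m L_i\succeq\m0$, and write $\m D_i=\m K_i+\m L_i-\m S_i$. Impose $\tr(\m K_i+\m L_i)\le P_i$. For each tight constraint $R_j=g_j$, impose
\begin{equation}\label{lp1}
2e_j\le\tr(\m H_j^T\Sg_j^{-1}\m H_j\m D_j)-\tr\left[\m F_i^T(\I-\Sg_j^{-1})\m F_i\m K_i\right].
\end{equation}
For each tight constraint $R_1+R_2=g_{sj}$, impose
\begin{equation}\label{lp2}
2(e_1+e_2)\le\tr\left[\Om_j^{-1}(\m H_j\m D_j\m H_j^T+\m F_i\m D_i\m F_i^T)\right]+\tr(\Dl_i\m K_i).
\end{equation}

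We claim that these constraints imply $\mu_1e_1+\mu_2e_2\le0$. Suppose not. After decreasing $e_1$ and $e_2$ slightly, we may assume that \eqref{lp1} and \eqref{lp2} are strict. Apply Lemma \ref{lem:inner} to the rates $R_i+\epsilon e_i$, with total covariances $\m S_i+\epsilon\m D_i$ and private covariances $\epsilon\m K_i$. Here $p_i=\frac\epsilon2\tr(\m H_i^T\m H_i\m K_i)+O(\epsilon^2)$. The first-order terms of \eqref{in1} and \eqref{in2} are exactly \eqref{lp1} and \eqref{lp2}, and \eqref{in3} holds for small $\epsilon$ by \eqref{dec}. For a ZIC use \eqref{HZ} instead, which has no counterpart of \eqref{in3}. Thus the perturbed pair is achievable for small $\epsilon>0$ and has a larger weighted sum. This contradiction proves the claim.

The constraints are linear. They are strictly satisfied when $\m K_i=\m L_i=\m0$ and $e_1,e_2$ are sufficiently negative. By Lagrangian duality there are $\alpha_j,\beta_j,\eta_i\ge0$, with $\alpha_j$ and $\beta_j$ zero for slack or omitted constraints, whose Lagrangian is nonpositive for all $e_i$ and all $\m K_i,\m L_i\succeq\m0$. The coefficient of $e_i$ must vanish, so $\mu_i=\alpha_i+\beta_1+\beta_2$. With $\m W_i$ as in \eqref{W}, the remaining terms are
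\begin{multline*}
\sum_i\Big\{\tr(\m W_i\m S_i)+\eta_i(P_i-\tr\m S_i)-\tr(\m W_i\m L_i)\\
-\tfrac12\tr\left[\left(2\m W_i+\alpha_j\m F_i^T(\I-\Sg_j^{-1})\m F_i-\beta_j\Dl_i\right)\m K_i\right]\Big\}\le0 .
\end{multline*}
Varying $\m L_i$ gives $\m W_i\succeq\m0$, and varying $\m K_i$ gives \eqref{nec}. Taking $\m K_i=\m L_i=\m0$ then gives $\tr(\m W_i\m S_i)=0$ and $\eta_i(P_i-\tr\m S_i)=0$. This proves (a).

Under the hypothesis of (b), each $j$ has $\alpha_j=0$, or $\m F_i=\m0$, or $\Gm_j=\I-\Sg_j^{-1}$. So \eqref{nec} is the same as \eqref{suff}, and Theorem \ref{thm:suff} applies.
\end{IEEEproof}

\begin{remark}
The hypothesis of (b) holds if every eigenvalue of $\m H_j\m S_j\m H_j^T$ is at least $\gamma_*$, for $j=1,2$. It holds at any signal-to-noise ratio if no interfered receiver has a tight single-user constraint. Assumption \eqref{dec} says that each receiver can decode the interference once its own signal is removed. If it fails for user $i$, then $R_j\le g_{sj}(\m S_j,\m S_i)-f_i(\m S_i)$, a rate that receiver $j$ achieves by treating the interference as noise.
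\end{remark}

For a ZIC, Lemma \ref{lem:outer} also applies to points at which joint decoding is not optimal.

\begin{theorem}\label{thm:Z}
Consider a ZIC, and let $N=\rank\m H_1$.
\begin{enumerate}
\item[(a)] If $(R_1,R_2)\in\Cc$, then $(\max\{R_1-0.09N,0\},R_2)\in\Hc$.
\item[(b)] If $N=1$, then $\Cc\cap\{R_1\ge R_*\}=\Hc\cap\{R_1\ge R_*\}$.
\item[(c)] If $N=1$ and $\Hc$ contains a pair with $R_1\ge R_*$ and $R_2=\max_{\tr\m S_2\le P_2}g_2(\m S_2)$, then $\Cc=\Hc$.
\end{enumerate}
\end{theorem}
\begin{IEEEproof}
Use \eqref{o1} with $j=2$, and \eqref{o2} and \eqref{o3} with $j=1$. These are the constraints \eqref{HZ}, except that $\sum_k\frac12\log(1+\lambda_k)$ is replaced by $\sum_k\psi(\lambda_k)$ in the bound on $R_1$. At most $N$ of the $\lambda_k$ are nonzero. The maximum of $\psi(\lambda)-\frac12\log(1+\lambda)$ is attained at $\lambda=r_*/(1-r_*)$ and equals $r_*+\frac12\log(1-r_*)<0.09$. This proves (a).

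If $N=1$, then $R_*\le R_1\le\psi(\lambda)$ forces $\lambda\ge\gamma_*$, where $\psi(\lambda)=\frac12\log(1+\lambda)$. This proves (b). In (c), every pair in $\Cc$ with $R_1<R_*$ is dominated by the given pair.
\end{IEEEproof}

\section{SIMO ICs}

Let $\m H_i=\m h_i$ and $\m F_i=\m f_i$ be column vectors, and let $\m S_i=P_i$. Then $\m W_i=0$, and \eqref{suff} becomes
\begin{equation}\label{simo}
\beta_j\left(\|\m h_i\|^2-\|\m f_i\|^2\right)\le\alpha_j\|\m f_i\|^2\min\{1-r_j,\ell(r_j)\}.
\end{equation}
The conditions of \cite[Section III]{SP} reduce here to strong interference, $\|\m f_i\|\ge\|\m h_i\|$. Condition \eqref{simo} also admits weak cross links.

The simplest case is the scalar ZIC with weak interference,
\begin{equation}\label{scalar}
Y_1=X_1+\sqrt a\,X_2+Z_1,\qquad Y_2=X_2+Z_2,\qquad 0<a<1 .
\end{equation}
Here the third bound in \eqref{HZ} increases with $K$ and the first decreases. So $\Hc$ is the union over $K\in[0,P_2]$ of the rectangles
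\begin{equation}\label{rect}
R_1\le\frac12\log\left(1+\frac{P_1}{1+aK}\right),\qquad
R_2\le\frac12\log(1+K)+\frac12\log\frac{1+P_1+aP_2}{1+P_1+aK}.
\end{equation}
Costa's corner point is the vertex for $K=0$, and it is achieved by joint decoding. Let $\mu_*$ be the smallest $\mu$ for which it maximizes $\mu R_1+R_2$ over $\Cc$.

\begin{proposition}\label{prop:slope}
For the channel \eqref{scalar}, put $r=1/(1+P_1)$ and $\Omega=1+P_1+aP_2$. Then
\begin{equation}\label{slope}
\max\left\{\frac{1-a}{a(1-r)},\ \frac{\log(1/a)-(1-a)/\Omega}{\ell(r)}\right\}\le\mu_*-1\le\frac{1-a}{a\min\{1-r,\ell(r)\}} .
\end{equation}
In particular,
\[
\mu_*=1+\frac{(1-a)(1+P_1)}{aP_1}\qquad\text{if }P_1\ge\gamma_* .
\]
If $P_1\ge\gamma_*(1+aP_2)$, then $\Cc$ is the union of the rectangles \eqref{rect}.
\end{proposition}
\begin{IEEEproof}
At the corner point the only multipliers for $(\mu,1)$ have $\alpha_1=\mu-1$, $\alpha_2=0$, $\beta_1=1$ and $W_i=0$. Theorems \ref{thm:suff} and \ref{thm:nec} give the upper bound and the first lower bound.

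The lower bounds are those of Costa and Nair \cite{CN}, and we recall the scheme behind the second. In a fraction $\epsilon$ of the time, user 1 is silent and user 2 sends with power $P'=\Omega/a-1$. In the remaining time they operate at the corner point for the powers $P_1/(1-\epsilon)$ and $(P_2-\epsilon P')/(1-\epsilon)$. The derivative of $\mu R_1+R_2$ at $\epsilon=0$ is
\[
\tfrac12\left[\log(1/a)-(1-a)/\Omega-(\mu-1)\ell(r)\right].
\]
It cannot be positive when the corner point is optimal.

The last claim is Theorem \ref{thm:Z}(c), with the pair given by $K=P_2$.
\end{IEEEproof}

\begin{remark}\label{rem:sharp}
Fix any $P_1<\gamma_*$, so that $r>r_*$ and $\ell(r)<1-r$. As $a\to1$ and $P_2\to\infty$, the ratio of the second lower bound in \eqref{slope} to the upper bound tends to one. Hence $\delta(r)$ cannot be decreased in \eqref{Gamma}.

For suitable $a$ and $P_2$, the second lower bound therefore exceeds the first. For $\mu-1$ strictly between them, \eqref{nec} holds but joint decoding is not optimal. So $r_*$ cannot be increased in Theorem \ref{thm:nec}(b).

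Finally, the first lower bound corresponds to the slope of \eqref{rect} at $K=0$. The time-sharing pairs above thus lie outside $\Hc$ for small $\epsilon$, while their $R_1$ tends to $\frac12\log(1+P_1)$. So $R_*$ cannot be decreased in Theorem \ref{thm:Z}(b).
\end{remark}

\section{MISO ICs}

When the receivers have one antenna each, \eqref{Gamma} applies to every nonzero cross link, and $r_j=e^{-2g_j(\m S_j)}\le e^{-2R_j}$. Thus Theorem \ref{thm:nec}(b) decides generally strong interference at every pair that satisfies \eqref{dec} and has $R_1,R_2\ge R_*$. For a MISO ZIC, Theorem \ref{thm:Z} gives the capacity region itself for $R_1\ge R_*$.

We make the sum-rate condition explicit for the MISO ZIC in the standard form of \cite[Section IV-A]{SP}:
\[
Y_1=X_1+\m f^T\m x_2+Z_1,\qquad Y_2=\m h^T\m x_2+Z_2,
\]
with $\m f=(\sqrt a,0)^T$, $\m h=(\cos\theta,\sin\theta)^T$ and $0<\theta<\pi/2$. We treat the case in which all three rate constraints are tight, called type III in \cite{SP}.

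\begin{proposition}\label{prop:miso}
Put $r=1/(1+P_1)$ and $s=\sqrt{ar}$, and assume $\cos\theta<\min\{s,1/s\}$. Let
\[
D=1+\frac{P_2s^2\sin^2\theta}{1+s^2-2s\cos\theta},\qquad \xi=\frac{1-s\cos\theta}{s(s-\cos\theta)},
\]
and consider the inequality
\begin{equation}\label{misoc}
\frac{D(1-s\cos\theta)}{s\cos\theta}+\frac{r\xi}{\xi+\Gamma}\le1 .
\end{equation}
Joint decoding achieves the sum-rate capacity, which is then $\frac12\log(D/r)$, if \eqref{misoc} holds with $\Gamma=\min\{1-r,\ell(r)\}$. It does so only if \eqref{misoc} holds with $\Gamma=1-r$. For $P_1\ge\gamma_*$ the two conditions coincide.
\end{proposition}
\begin{IEEEproof}
Define $\phi\in(0,\pi/2)$ by $\cot\phi=(s-\cos\theta)/\sin\theta$, so that $\sin(\theta+\phi)=s\sin\phi$. Put $\m u=(\sin\phi,\cos\phi)^T$ and $\m w=(\cos\phi,-\sin\phi)^T$. Take $S_1=P_1$ and $\m S_2=P_2\m u\m u^T$. The pair $R_1=\frac12\log(1/r)$, $R_2=\frac12\log D$ makes all three constraints tight.

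Multipliers for $(1,1)$ have $\alpha_1=\alpha_2=\alpha$ and $\beta_1=\beta=1-\alpha$, with
\[
\m W_2=\eta_2\I-\frac{\alpha\m h\m h^T+\beta r\m f\m f^T}{2D}.
\]
The equation $\m W_2\m u=\m0$ has exactly one solution, namely
\[
\frac\beta\alpha=\xi,\qquad \m W_2=k\m w\m w^T,\qquad 2k=\frac{\alpha\sin\theta\cos\theta}{D\sin\phi\cos\phi}>0 .
\]
Conditions \eqref{suff} and \eqref{nec} read $2k\m w\m w^T+(\beta+\alpha\Gamma)\m f\m f^T\succeq\beta\m h\m h^T$, with the two stated values of $\Gamma$. The vectors $\m f$ and $\m w$ form a basis, and $\m h=\sqrt r\,\m f-(\sin\theta/\sin\phi)\m w$. So the matrix inequality is equivalent to
\[
\frac{\beta\sin^2\theta}{2k\sin^2\phi}+\frac{\beta r}{\beta+\alpha\Gamma}\le1,
\]
which is \eqref{misoc}. The existence of multipliers shows that the chosen pair has the largest joint decoding sum rate. Now apply Theorems \ref{thm:suff} and \ref{thm:nec}.
\end{IEEEproof}

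The type III condition in \cite[Proposition 4]{SP} is \eqref{misoc} with $\Gamma=0$.

\section{Numerical examples}

\begin{example}
Take the MISO ZIC with $P_1=4$, $a=5$ and $\cos\theta=4/5$. Then $s=\xi=1$ and $D=1+0.9P_2$. By Proposition \ref{prop:miso}, joint decoding achieves the sum-rate capacity if and only if $P_2\le230/81\approx2.84$. The condition of \cite{SP} covers $P_2\le22/9\approx2.44$.
\end{example}

\begin{example}
Example 4 of \cite{SP} is the MISO ZIC with $a=6$, $\theta=0.2\pi$, $P_1=9$ and $P_2=3$. There the boundary of $\Cc$ is determined from the corner point $(0.8474,0.6931)$ to the point $(0.9442,0.6724)$, and a gap remains beyond it. At the corner point user 2 has its largest possible rate, and $0.8474>R_*$. By Theorem \ref{thm:Z}(c), the capacity region of this channel is $\Hc$.
\end{example}

\begin{example}
Take the scalar ZIC \eqref{scalar} with $a=1/2$, $P_1=20$ and $P_2=8$. Since $20>5\gamma_*$, its capacity region is the union of the rectangles \eqref{rect}. The slope at Costa's corner point is given by $\mu_*=2.05$.
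\end{example}

\section{Conclusion}

Above the signal-to-noise ratio $\gamma_*$, and under assumption \eqref{dec} for two-sided channels, joint decoding is optimal exactly when a small private message does not improve it to first order. Below $\gamma_*$ this statement is false in general, because time sharing can help. The same converse gives the capacity region of ZICs with $\rank\m H_1=1$ wherever $R_1\ge R_*$.

Three cases remain open. Below $\gamma_*$ there is a gap between Theorems \ref{thm:suff} and \ref{thm:nec}. When $r_j>1/2$ and $\rank\m F_i>1$, our sufficient condition makes no use of $\alpha_j$. For two-sided channels, necessity is not proved without \eqref{dec}.

\appendices
\section{A variational problem}

To prove Lemma \ref{lem:key}, we keep only one consequence of the independence of $\m v$ and $\m y$: after centering $\m v$, the pair $(\m y,\m y+\m v)$ is a martingale. We maximize entropy over all such martingales. The maximizer moves mass only within the flat pieces of a convex function, and Appendix B refines these pieces step by step. The refinement is in the spirit of needle decompositions \cite{Kl}. The regularization used below is that of barycentric optimal transport \cite{GJ}.

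In the appendices, vectors are written in italics. Let $Y=X+Z$ in $\R^d$, where $E\|X\|^2<\infty$ and $Z$ is an independent Gaussian vector with covariance at least $\I/\bar t$, for some $\bar t\ge1$. The density $p$ of $Y$ is smooth and positive, and
\begin{equation}\label{floor}
y\mapsto\tfrac12\bar t\|y\|^2+\log p(y)\quad\text{is convex.}
\end{equation}
Put $\rho=-\nabla\log p(Y)$. Then $E\rho=0$, $E[Y\rho^T]=\I$, and $E[\rho\rho^T]=\m J$ is finite.

An \emph{extension} is a random vector $T$ that has a density and finite second moments and satisfies $E[T|Y]=Y$. Let $\Kc$ be the class of convex functions on $\R^d$ that are bounded above by a multiple of $1+\|y\|^2$. Their subgradients grow at most linearly. For $U\in\Kc$ define
\[
G(U)=\sup_T\left\{h(T)-h(Y)-E[U(T)-U(Y)]\right\},
\]
where the supremum is over extensions. A map $\Phi$ is \emph{monotone} if $(\Phi(a)-\Phi(a'))\cdot(a-a')\ge0$ for all $a,a'$.

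We use the following standard facts \cite{EG,Rock}.
\begin{itemize}
\item A family of convex functions that is bounded in $L^1_{\rm loc}$ is relatively compact for locally uniform convergence. Along a convergent sequence the gradients converge almost everywhere.
\item A convex function is twice differentiable almost everywhere, and the Hessians of its mollifications converge almost everywhere to its Hessian.
\item (Strassen \cite{Str}.) Let $\hat Y$ and a probability density $q$ have finite first moments. If $E\varphi(\hat Y)\le\int\varphi q$ for all Lipschitz convex $\varphi$, then there is $T$ with density $q$ and $E[T|\hat Y]=\hat Y$.
\end{itemize}

\begin{lemma}\label{lem:var}
Let $U\in\Kc$, with $U-\frac t2\|y\|^2$ convex for some $t>0$. There are $c\in\Kc$ and an extension $T$ with density $q=e^{c-U}$ such that:
\begin{enumerate}
\item[(a)] $Ec(T)=Ec(Y)$, and $A:=\nabla c(Y)=\nabla c(T)$ almost surely;
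\item[(b)] $T$ attains $G(U)$, and $G(U)=D(p\|q)<\infty$;
\item[(c)] for every Lipschitz monotone $\Phi:\R^d\to\R^d$,
\begin{equation}\label{mono}
0\le E[\Phi(A)\cdot\rho]\le E\left[\Phi(A)\cdot(\nabla U(T)-A)\right].
\end{equation}
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
\emph{Step 1: a regularized problem.} For convex $c$ and $0<\tau\le1$, let
\[
c_\tau(y)=\min_w\left\{c(w)+\frac{\|w-y\|^2}{2\tau}\right\},
\]
and call the minimizing $w$ the proximal point of $y$. The function $c_\tau$ is convex, has a $(1/\tau)$-Lipschitz gradient, and increases to $c$ as $\tau\downarrow0$. For $\tau=0$, put $c_0=c$ and let the proximal point be $y$ itself.

For $\tau\in[0,1]$, maximize $Ec_\tau(Y)$ over convex $c$ with $\int e^{c-U}\le1$. Jensen's inequality on the unit ball around $y$ shows that every feasible $c$ satisfies $c(y)\le C(1+\|y\|^2)$, with $C$ depending only on $U$. Some constant function is feasible and $c_\tau\le c$, so $Ec(Y)$ is bounded below for near-maximizers. These are therefore bounded in $L^1(p)$, and their subgradients are bounded by $C'(1+\|y\|)$, uniformly in $\tau$. Compactness and Fatou's lemma give a maximizer $c$. Necessarily $q=e^{c-U}$ has integral one, and $c$ minimizes
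\[
\log\int e^{c-U}-Ec_\tau(Y)
\]
over all convex functions.

\emph{Step 2: the martingale.} Let $\hat Y$ be the proximal point of $Y$ for $c$. Let $\varphi$ be convex and Lipschitz, and let $\hat Y^\epsilon$ be the proximal point of $Y$ for $c^\epsilon=(1-\epsilon)c+\epsilon\varphi$. Then
\[
(c^\epsilon)_\tau(Y)\ge c_\tau(Y)+\epsilon(\varphi-c)(\hat Y^\epsilon).
\]
By minimality, $\epsilon^{-1}\log\int e^{\epsilon(\varphi-c)}q\ge E(\varphi-c)(\hat Y^\epsilon)$. The left side is finite at $\epsilon=1$, and it decreases to $\int(\varphi-c)q$ as $\epsilon\downarrow0$. Dominated convergence on the right gives
\begin{equation}\label{first}
\int(\varphi-c)q\ge E(\varphi-c)(\hat Y).
\end{equation}

Taking $\varphi=0$ gives $\int cq\le Ec(\hat Y)\le Ec(Y)$. Jensen's inequality gives $\int(U/2-c)q\le\log\int e^{-U/2}$. Hence $\int Uq$, and so the second moment of $q$, is bounded uniformly in $\tau$.

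Replacing $\varphi$ by $L\varphi$ in \eqref{first} and letting $L\to\infty$ gives $\int\varphi q\ge E\varphi(\hat Y)$. By Strassen's theorem there is $T$ with density $q$ and $E[T|Y]=\hat Y$; take it conditionally independent of $Y$ given $\hat Y$. Jensen's inequality and the case $\varphi=0$ now give $Ec(T)=Ec(\hat Y)$.

Put $A=\nabla c_\tau(Y)$. This is a subgradient of $c$ at $\hat Y$, and $Y=\hat Y+\tau A$. The nonnegative variable $c(T)-c(\hat Y)-A\cdot(T-\hat Y)$ has mean zero, so it vanishes almost surely. Thus $A$ is a subgradient of $c$ at $T$. Since $T$ has a density, $A=\nabla c(T)$.

For $\tau=0$ this proves (a). It also proves (b), because every extension $T'$ satisfies
\[
h(T')-EU(T')\le-Ec(T')\le-Ec(Y),
\]
with equality throughout for $T$.

\emph{Step 3: inequality \eqref{mono} for $\tau>0$.} The proximal point of $\tilde T=T+\tau A$ is $T$, so $c_\tau(\tilde T)=c(T)+\frac\tau2\|A\|^2$. It follows that
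\[
E[\tilde T|Y]=Y,\qquad E[c_\tau(\tilde T)|Y]=c_\tau(Y).
\]
Write $\partial^2_eg(y)=g(y+e)+g(y-e)-2g(y)$. For a unit vector $e$ that is a function of $Y$, and for $s>0$, Jensen's inequality gives
\[
\partial^2_{se}c_\tau(Y)\le E\left[\partial^2_{se}c_\tau(\tilde T)\,\middle|\,Y\right].
\]
The variable inside the expectation is at most $s^2/\tau$. It is also at most $\partial^2_{se}c(T)$, since $c_\tau(\tilde T\pm se)\le c(T\pm se)+\frac\tau2\|A\|^2$. Divide by $s^2$ and let $s\to0$. The reverse Fatou lemma gives
\begin{equation}\label{hess}
e^T\nabla^2c_\tau(Y)e\le E\left[e^T\nabla^2c(T)e\,\middle|\,Y\right].
\end{equation}

Let $\Phi$ be smooth, Lipschitz and monotone. The symmetric part $\m B$ of its Jacobian is bounded and positive semidefinite. Integrate by parts, and apply \eqref{hess} to the eigenvectors of $\m B(A)$:
\[
0\le E\tr\left[\m B(A)\nabla^2c_\tau(Y)\right]=E[\Phi(A)\cdot\rho]\le E\tr\left[\m B(A)\nabla^2c(T)\right].
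\]
For a mollification $\tilde c$ of $c$, integration by parts against $q$ gives
\[
\int\tr\left[\m B(\nabla\tilde c)\nabla^2\tilde c\right]q=\int\Phi(\nabla\tilde c)\cdot(\nabla U-\nabla c)\,q .
\]
There are no terms at infinity, because $\Phi(\nabla\tilde c)$ and $\nabla U-\nabla c$ grow at most linearly and $q$ has finite second moments. The integrand on the left is nonnegative. Letting $\tilde c\to c$, with Fatou's lemma on the left and dominated convergence on the right, we obtain
\[
E\tr\left[\m B(A)\nabla^2c(T)\right]\le E\left[\Phi(A)\cdot(\nabla U(T)-A)\right].
\]
This proves \eqref{mono} for $\tau>0$ and smooth $\Phi$.

\emph{Step 4: the limit $\tau\to0$.} Along a sequence $\tau\to0$, the maximizers converge locally uniformly to a convex function $c$. Their regularizations converge pointwise to $c$ as well, by the uniform gradient bound. By Fatou's lemma, $c$ is a maximizer for $\tau=0$. The densities $q$ then converge pointwise, and hence in $L^1$.

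The middle term of \eqref{mono} converges by dominated convergence. The variable in the last term is a function of $T$, and it converges in distribution. It is uniformly integrable, because $\|\Phi(A)\|$ is at most a fixed multiple of $1+\|Y\|$ and $\nabla U(T)-A$ is bounded in $L^2$. Thus \eqref{mono} holds for this $c$, with $T$ given by Step 2. A general Lipschitz monotone $\Phi$ is a uniform limit of its mollifications.
\end{IEEEproof}

For any function $A$ of $Y$, put
\[
\tilde Y=Y-E[Y|A],\qquad\tilde\rho=\rho-E[\rho|A],\qquad
\nu(A)=E\|\tilde Y\|^2,\qquad\kappa(A)=E[\tilde Y\cdot\tilde\rho].
\]

\begin{lemma}\label{lem:cons}
In the setting of Lemma \ref{lem:var},
\begin{equation}\label{kap}
t\left(\nu(A)+E\|T-Y\|^2\right)\le\kappa(A)\le d .
\end{equation}
If $U(y)=\frac12\sum_k\Lambda_ky_k^2$ with $0<\Lambda_k\le\frac12$, then also
\begin{equation}\label{coord}
E(T_k-Y_k)^2\le\frac1{\Lambda_k}-2+J_{kk}.
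\end{equation}
\end{lemma}
\begin{IEEEproof}
Let $b(A)=E[Y|A]=E[T|A]$. Given $A=a$, the vector $Y$ lies in the closed convex set of minimizers of $w\mapsto c(w)-a\cdot w$. Hence so does $b(a)$.

We first show that \eqref{mono} holds for $\Phi=b$. Let $z:\R^d\to\R^d$ be $L$-Lipschitz, and for $\epsilon>0$ put
\[
\Phi_0(a)=\arg\min_w\left\{c(w)-a\cdot w+\tfrac\epsilon2\|w-z(a)\|^2\right\}.
\]
Comparison with $w=b(a)$ gives $\|\Phi_0(a)-z(a)\|\le\|b(a)-z(a)\|$. The vector $a-\epsilon(\Phi_0(a)-z(a))$ is a subgradient of $c$ at $\Phi_0(a)$. Subgradients are monotone, so the increments between any two points satisfy
\[
\Delta\Phi_0\cdot\Delta a\ge\epsilon\|\Delta\Phi_0\|^2-\epsilon\|\Delta\Phi_0\|\|\Delta z\|\ge-\tfrac14\epsilon L^2\|\Delta a\|^2 .
\]
The first inequality shows that $\Phi_0$ is Lipschitz. The second shows that $\Phi(a)=\Phi_0(a)+\frac14\epsilon L^2a$ is monotone. Moreover,
\[
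\|\Phi(A)-b(A)\|_{L^2}\le2\|z(A)-b(A)\|_{L^2}+\tfrac14\epsilon L^2\|A\|_{L^2}.
\]
Choose first $z$ and then $\epsilon$ to make this small. Thus \eqref{mono} holds for $b$.

Now $\kappa(A)=d-E[b(A)\cdot\rho]\le d$. The vector $\nabla U(T)-A$ is the score of $q$, so $E[T\cdot(\nabla U(T)-A)]=d$. Let $U'(b)$ be the subgradient of least norm of $U$ at $b$. Since $E[T-b(A)|A]=0$,
\begin{align*}
\kappa(A)&\ge E\left[(T-b(A))\cdot(\nabla U(T)-A)\right]\\
&=E\left[(T-b(A))\cdot\left(\nabla U(T)-U'(b(A))\right)\right]\ge tE\|T-b(A)\|^2 .
\end{align*}
The last expectation equals $\nu(A)+E\|T-Y\|^2$. This proves \eqref{kap}.

For \eqref{coord}, apply \eqref{mono} to the map that keeps coordinate $k$ and sets the others to zero. Write $\Lambda=\Lambda_k$ and $\sigma=\Lambda Y_k-A_k$. Then $E[\sigma\rho_k]=\Lambda-E[A_k\rho_k]\le\Lambda$, and
\[
E\sigma^2+\Lambda^2E(T_k-Y_k)^2=E(\Lambda T_k-A_k)^2=\Lambda-E[A_k(\Lambda T_k-A_k)]\le E[\sigma\rho_k].
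\]
Also $E\sigma^2\ge2\Lambda E[\sigma\rho_k]-\Lambda^2J_{kk}$. Since $1-2\Lambda\ge0$, these bounds give
\[
\Lambda^2E(T_k-Y_k)^2\le(1-2\Lambda)\Lambda+\Lambda^2J_{kk}.
\]
\end{IEEEproof}

\section{Proof of Lemma \ref{lem:key}}

Write $G(\Lm)$ for $G(U)$ with $U(y)=\frac12y^T\Lm y$. For this $U$ and any extension, $E[U(T)-U(Y)]=\frac12E[(T-Y)^T\Lm(T-Y)]$. The main step is to prove
\begin{equation}\label{iso}
G(r\I)\le\tfrac12\ell(r)\tr\m J
\end{equation}
in two cases: $r=r_*$ with $\bar t$ arbitrary, and $r_*<r\le1$ with $\bar t=1$.

\emph{Step 1: a family of quadratic forms.} For $r\le t\le\bar t$, put
\[
w(t)=\begin{cases}\frac12\log(t/r),&r=r_*,\\ \min\{\frac12\log(t/r),\ell(r)\},&r>r_*,\end{cases}
\qquad g(t)=t-r-\log(t/r)+2w(t),
\]
and
\[
B_t(A)=\tfrac12E\left[\ell(r)\|\tilde\rho\|^2-2w(t)\,\tilde\rho\cdot\tilde Y+g(t)\|\tilde Y\|^2\right].
\]
We check that this form is positive semidefinite, that is, $g\ge0$ and $w^2\le\ell(r)g$. The case $r=1$ is trivial.

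The derivative of $\chi(x)=(\log x)^2/(x-1)$, for $x>1$, has the sign of $2(1-1/x)-\log x$. So $\chi$ increases up to $x=1/r_*$ and then decreases, and its maximum is $4r_*\ell(r_*)$. Wherever $w=\frac12\log(t/r)$, we have $g=t-r$, and the required inequality is $\chi(t/r)\le4r\ell(r)$. This settles the case $r=r_*$.

Let $r_*<r<1$. Then $\ell(r)<1-r$, so $t_0=re^{2\ell(r)}<1$. For $t\ge t_0$ we have $w=\ell(r)$ and $g=\ell(r)+\ell(t)$, and the inequality holds. For $t\le t_0$ it follows from $\chi(t/r)\le\chi(t_0/r)$, since $t_0/r<1/r_*$.

Next, for fixed $A$ and $t\ne t_0$,
\[
-\frac{d}{dt}B_t(A)=\frac12\left(\frac{\kappa}{t}-\nu\right)+\left(\frac1{2t}-w'(t)\right)(\nu-\kappa).
\]
If $r=r_*$, the last term vanishes. If $r>r_*$, its first factor is nonnegative. Its second factor is $E[\tilde Y\cdot(\tilde Y-\tilde\rho)]$. This is nonnegative because $Y-\rho$ is a monotone function of $Y$, by \eqref{floor} with $\bar t=1$; compare two copies of $Y$ that are conditionally independent given $A$. Hence for $t<t'$,
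\begin{equation}\label{drop}
B_t(A)-B_{t'}(A)\ge\tfrac12\left[\kappa(A)\log(t'/t)-(t'-t)\nu(A)\right].
\end{equation}

\emph{Step 2: downward induction.} Fix $r=s_0<s_1<\dots<s_m=\bar t$, and put
\[
\epsilon_k=\frac d2\sum_{l=k}^{m-1}\ell(s_{l+1}/s_l).
\]
We claim that for every $k$, every extension $T$, and every $c\in\Kc$ with $Ec(T)=Ec(Y)$,
\begin{equation}\label{ind}
h(T)-h(Y)-\frac{s_k}2E\|T-Y\|^2\le B_{s_k}(\nabla c(Y))+\epsilon_k .
\end{equation}

For $k=m$, \eqref{floor} and Jensen's inequality give
\[
h(T)\le-E\log p(T)\le h(Y)+\tfrac12\bar t\,E\|T-Y\|^2 .
\]
So the left side of \eqref{ind} is nonpositive, while the right side is nonnegative.

Assume \eqref{ind} for $k+1$, and write $t=s_k$ and $t'=s_{k+1}$. Fix $T$ and $c$ as in the claim. For a positive integer $L$, apply Lemma \ref{lem:var} to
\[
U_L(y)=\tfrac t2\|y\|^2+Lc(y).
\]
This gives $c^L$, $T_L$, $q_L$ and $A_L$. Put $v_L=E\|T_L-Y\|^2$. Then
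\begin{align*}
h(T)-h(Y)-\tfrac t2E\|T-Y\|^2
&\overset{(a)}\le G(U_L)\\
&\overset{(b)}\le h(T_L)-h(Y)-\tfrac t2v_L\\
&\overset{(c)}\le B_{t'}(A_L)+\epsilon_{k+1}+\tfrac12(t'-t)v_L\\
&\overset{(d)}\le B_{t'}(A_L)+\epsilon_{k+1}+\tfrac12(t'-t)\left(\kappa(A_L)/t-\nu(A_L)\right)\\
&\overset{(e)}\le B_t(A_L)+\epsilon_k .
\end{align*}
Here (a) uses $Ec(T)=Ec(Y)$, and (b) uses $Ec(T_L)\ge Ec(Y)$. Step (c) is the induction hypothesis for $(T_L,c^L)$, and (d) is \eqref{kap}. Step (e) follows from \eqref{drop} and $\kappa(A_L)\le d$.

It remains to let $L\to\infty$. By (b) and Lemma \ref{lem:var},
\[
D(p\|q_L)=G(U_L)\le G(t\I)<\infty .
\]
Since $E|\log(p/q_L)(Y)|\le D(p\|q_L)+2$, the functions $c^L-Lc=\log q_L+\frac t2\|y\|^2$ are bounded in $L^1(p)$. Thus the convex functions $c^L/L$ converge to $c$ in $L^1(p)$, and hence locally uniformly. Therefore $A_L/L\to\nabla c(Y)$ almost surely.

By Step 1 there is a fixed linear function $\Xi$ of $(\rho,Y)$ such that, for every $A$,
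\[
B_t(A)=E\|\Xi-E[\Xi|A]\|^2=\inf_\varphi E\|\Xi-\varphi(A)\|^2,
\]
where $\varphi$ runs over bounded continuous maps. Using $\varphi(A_L/L)$ as a test function for $A_L$, we get
\[
\limsup_{L\to\infty}B_t(A_L)\le B_t(\nabla c(Y)).
\]
This proves \eqref{ind}.

Now take $k=0$ and $c=0$. Since $w(r)=g(r)=0$, the right side of \eqref{ind} is $\frac12\ell(r)\tr\m J+\epsilon_0$. As the partition is refined, $\epsilon_0\to0$. This proves \eqref{iso}.

\emph{Step 3: general $\Lm$.} Let $\Lm\preceq r\I$ with $r\le\frac12$. Rotate the coordinates so that $\Lm$ is diagonal, with entries $\Lambda_k$. Let $\Lm'$ be diagonal with $\Lm\preceq\Lm'\preceq r\I$. The maximizer for $\Lm$ is a competitor for $\Lm'$, so \eqref{coord} gives
\[
G(\Lm)\le G(\Lm')+\frac12\sum_k(\Lambda_k'-\Lambda_k)\left(\frac1{\Lambda_k}-2+J_{kk}\right).
\]
Apply this along finer and finer partitions of the segment from $\Lm$ to $r\I$. Together with \eqref{iso}, it gives
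\begin{align*}
2G(\Lm)&\le\sum_k\left[\ell(r)J_{kk}+\log\frac r{\Lambda_k}+(r-\Lambda_k)(J_{kk}-2)\right]\\
&=\sum_k\left[\ell(\Lambda_k)-(1-\Lambda_k-\delta(r))(1-J_{kk})\right].
\end{align*}
The equality uses $\delta(r)=1-r-\ell(r)$ for $r\ge r_*$. When $\Lm=r\I$, the same bound is \eqref{iso} itself, for every $r\in[r_*,1]$.

Finally, take $Y=\m y$. Then $T=\m y+\m v-E\m v$ is an extension, so
\[
h(\m v+\m y)-h(\m y)\le G(\Lm)+\tfrac12\tr(\Lm\m Q).
\]
This proves \eqref{key}. \hfill\IEEEQEDclosed

\begin{thebibliography}{99}
\bibitem{SP} X. Shang and H. V. Poor, ``Capacity region of vector Gaussian interference channels with generally strong interference,'' arXiv:1108.1136, 2011.
\bibitem{HK} T. S. Han and K. Kobayashi, ``A new achievable rate region for the interference channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 27, pp. 49--60, 1981.
\bibitem{Sato} H. Sato, ``The capacity of the Gaussian interference channel under strong interference,'' \emph{IEEE Trans. Inf. Theory}, vol. 27, pp. 786--788, 1981.
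\bibitem{SCKP} X. Shang, B. Chen, G. Kramer, and H. V. Poor, ``Capacity regions and sum-rate capacities of vector Gaussian interference channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 56, pp. 5030--5044, 2010.
\bibitem{Costa85} M. H. M. Costa, ``On the Gaussian interference channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 31, pp. 607--615, 1985.
\bibitem{PW} Y. Polyanskiy and Y. Wu, ``Wasserstein continuity of entropy and outer bounds for interference channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 62, pp. 3992--4002, 2016.
\bibitem{CN} M. H. M. Costa and C. Nair, ``Gaussian Z-interference channel: Around the corner,'' in \emph{Proc. Inf. Theory Appl. Workshop}, 2016.
\bibitem{GN} A. Gohari and C. Nair, ``Outer bounds for multiuser settings: The auxiliary receiver approach,'' \emph{IEEE Trans. Inf. Theory}, vol. 68, pp. 701--736, 2022.
\bibitem{GNN} A. Gohari, C. Nair, and D. Ng, ``An information inequality motivated by the Gaussian Z-interference channel,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2021.
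\bibitem{claim} ``The capacity region of the one-sided Gaussian interference channel,'' arXiv:1509.02200, 2015.
\bibitem{Liu} J. Liu, ``Stability of the Gaussian stationary point in the Han-Kobayashi region for Z-interference channels,'' arXiv:2209.00163, 2022.
\bibitem{CNNW} M. H. M. Costa, C. Nair, D. Ng, and Y. N. Wang, ``On the structure of certain non-convex functionals and the Gaussian Z-interference channel,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2020.
\bibitem{Wyd} R. Wydaeghe, ``A counterexample to the conjectured optimality of Gaussian Han--Kobayashi coding,'' arXiv:2612.24778, 2026.
\bibitem{CMGE} H.-F. Chong, M. Motani, H. K. Garg, and H. El Gamal, ``On the Han--Kobayashi region for the interference channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 54, pp. 3188--3195, 2008.
\bibitem{OV} F. Otto and C. Villani, ``Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality,'' \emph{J. Funct. Anal.}, vol. 173, pp. 361--400, 2000.
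\bibitem{ALPC} E. Aras, K.-Y. Lee, A. Pananjady, and T. A. Courtade, ``A family of Bayesian Cram\'er--Rao bounds, and inequalities for log-concave priors,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 2019.
\bibitem{LS} T. Liu and S. Shamai, ``A note on the secrecy capacity of the multiple-antenna wiretap channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 55, pp. 2547--2553, 2009.
\bibitem{Kl} B. Klartag, ``Needle decompositions in Riemannian geometry,'' \emph{Mem. Amer. Math. Soc.}, vol. 249, no. 1180, 2017.
\bibitem{GJ} N. Gozlan and N. Juillet, ``On a mixture of Brenier and Strassen theorems,'' \emph{Proc. London Math. Soc.}, vol. 120, pp. 434--463, 2020.
\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}. CRC Press, 1992, ch. 6.
\bibitem{Rock} R. T. Rockafellar, \emph{Convex Analysis}. Princeton Univ. Press, 1970.
\bibitem{Str} V. Strassen, ``The existence of probability measures with given marginals,'' \emph{Ann. Math. Statist.}, vol. 36, pp. 423--439, 1965.
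\end{thebibliography}
\end{document}
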